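\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\renewcommand{\H}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bs}{\backslash}
\newcommand{\sm}{\setminus}
\newcommand{\from}{\colon}
\newcommand{\rr}{\mathfrak r}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{A Lefschetz Theorem for Nearly Fuchsian Surfaces in Hyperbolic 3-Manifolds}
\author{Claude}
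\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in a closed hyperbolic 3-manifold $M$, every surface subgroup that is close enough to Fuchsian maps onto $H_1(M;\Q)$, apart from the Fuchsian subgroups in finitely many commensurability classes. We also show that the gap theorem of Al Assal and Lowe, known for geometrically finite manifolds of infinite volume, holds for every infinite regular cover of $M$ whose deck group is non-amenable or virtually maps onto $\Z$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M=\Gamma\bs\H^3$ be a closed oriented hyperbolic 3-manifold. A subgroup $S<\Gamma$ is \emph{$K$-quasi-Fuchsian} if some $K$-quasiconformal homeomorphism of the sphere conjugates a cocompact lattice of $\PSL_2(\R)$ to $S$.

Kahn and Markovi\'c \cite{KM12} found such subgroups for every $K>1$, and their method has proved very flexible. Liu and Markovi\'c \cite{LM15} used it to represent a multiple of any second homology class by a quasi-Fuchsian surface. Lafont, Rao and Sun \cite{LRS26} used it to prescribe the image of a quasi-Fuchsian subgroup in any \emph{finite} quotient of $\Gamma$.

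There are also constraints as $K\to1$. Han \cite{Han25} and Al Assal and Lowe \cite{AL25} showed that the surfaces become dense in $M$, although by \cite{Al23} they need not equidistribute. Al Assal and Lowe also proved a gap theorem: in a geometrically finite hyperbolic 3-manifold of infinite volume, every $K$-quasi-Fuchsian subgroup with $K$ close to $1$ is Fuchsian. These results leave open what the surfaces do in \emph{infinite} quotients of $\Gamma$, starting with $H_1(M)$. An infinite regular cover of $M$ other than $\H^3$ is never geometrically finite, so the gap theorem does not apply to it.

We say that a statement holds for \emph{almost all nearly Fuchsian subgroups} if there are $K>1$ and finitely many closed totally geodesic surfaces in $M$ such that it holds for every $K$-quasi-Fuchsian $S<\Gamma$ that preserves no lift of these surfaces. The excluded subgroups are thus all Fuchsian. We write $\ell(\gamma)$ for translation length, and $\|\varphi\|$ for the supremum norm of the harmonic form in a class $\varphi\in H^1(M;\R)$. Our main theorem is the following.

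\begin{thm}\label{main}
For almost all nearly Fuchsian subgroups $S<\Gamma$, the map $H_1(S;\Q)\to H_1(M;\Q)$ is surjective. More precisely, there exists $\kappa=\kappa(M)>0$ such that almost all nearly Fuchsian subgroups $S$ have this property: for every $\varphi\in H^1(M;\R)$ there is a nontrivial $\gamma\in S$ with $\varphi(\gamma)\ge\kappa\|\varphi\|\ell(\gamma)$.
\end{thm}

This is an analogue of the Lefschetz hyperplane theorem in degree one. For totally geodesic submanifolds of arithmetic manifolds, there are earlier results of this type in which a class is restricted to a whole family of Hecke translates; see \cite{Ber03}. Here one surface detects every class, and $M$ need not be arithmetic. We cannot replace $\Q$ by $\Z$, because a finite-index subgroup of $S$ is again $K$-quasi-Fuchsian. We also cannot drop the exceptions, because the class dual to an embedded non-separating totally geodesic surface vanishes on that surface.

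Our second theorem concerns other quotients.

\begin{thm}\label{quotients}
Suppose $N$ is a nontrivial normal subgroup of $\Gamma$, and $Q=\Gamma/N$. For almost all nearly Fuchsian subgroups $S$, the image of $S$ in $Q$
\begin{enumerate}[(1)]
\item has finite index, if $Q$ is virtually nilpotent or has property (T);
\item is infinite, if a finite-index subgroup of $Q$ maps onto $\Z$;
\item is non-amenable, if $Q$ is non-amenable.
\end{enumerate}
\end{thm}

\begin{cor}\label{gap}
Suppose $M'\to M$ is a regular cover whose deck group is non-amenable or virtually maps onto $\Z$. Then there exists $K>1$ such that every $K$-quasi-Fuchsian subgroup of $\pi_1(M')$ is Fuchsian, and the corresponding surfaces cover only finitely many totally geodesic surfaces of $M$.
\end{cor}

Every infinite deck group that is solvable, linear or word-hyperbolic satisfies this hypothesis.

We now explain the proof of Theorem \ref{main}. Density in $M$ is not enough, since it does not say in which sheet of a cover the surface comes near a given point. Instead, suppose a small class $\varphi\ne0$ vanishes on each of a sequence of surfaces with $K\to1$. We proceed as follows.
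\begin{enumerate}
\item Map the unit tangent bundle of each surface into the frame bundle of $M$, almost equivariantly for $\PSL_2(\R)$.
\item Weight the Haar measure by $e^{\psi}$, where $\psi$ is a primitive of $\varphi$ on the surface.
\item Discard the mass that collects on finitely many totally geodesic surfaces, and take a limit. The result is a \emph{conformal measure}: $\PSL_2(\R)$ distorts it exactly by the exponential of the integral of $\varphi$.
\item Show that a conformal measure lives on totally geodesic surfaces on which $\varphi$ vanishes. This contradicts the choice made in Step 3.
\end{enumerate}

The difficulty is in Step 4. The measure is not invariant, so Ratner's theorem \cite{Rat91} does not apply. We use her argument of polynomial divergence \cite{Rat83}, for which see also \cite{Ein06}, with weighted averages along horocycles. Two nearby horocycles separate only after a time determined by their distance. At just that time, nearly all of the weight might sit at the start of the horocycle, and then the argument gives nothing. Related problems with non-uniform measures along horocycles are treated in \cite{Lin06} and \cite{MO15}, and our covering estimates are of the kind used in \cite{Lin06}. We get around the problem by counting scales. Nearby horocycles exist at a definite proportion of scales, while the proportion of scales at which the weight is concentrated tends to $0$ with $\|\varphi\|$. A measure carried by a single plane needs a different argument, for which we rely on a theorem of Solan \cite{Sol24}.

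An infinite deck group is of one of three kinds:
\begin{enumerate}
\item it virtually maps onto $\Z$;
\item it is non-amenable, and does not virtually map onto $\Z$;
\item it is amenable, and does not virtually map onto $\Z$.
\end{enumerate}
We do not settle the third case, which includes the Grigorchuk group. Nor do we decide whether the image of $S$ has finite index in every proper quotient. Our constants are not effective.

Section \ref{sec:geometry} carries out Steps 1 to 3. Section \ref{sec:rigidity} classifies conformal measures and is the core of the paper. Section \ref{sec:nonamenable} treats non-amenable quotients by a separate argument, based on an ergodicity theorem of Mohammadi and Oh. In Section \ref{sec:final} we deduce the results stated above.

\section{Some geometry of nearly Fuchsian surfaces}\label{sec:geometry}

\subsection{The structure of \texorpdfstring{$\PSL_2(\C)$}{PSL(2,C)} and its Lie algebra}

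Let $G=\PSL_2(\C)$ and $H=\PSL_2(\R)$. Let $o\in\H^3$ be the point fixed by $\PSU(2)$, and put $|g|=d(o,go)$. The frame bundle of $M$ is $F=\Gamma\bs G$, with a metric induced by a left-invariant Riemannian metric on $G$. We write $A<H$ for the positive diagonal subgroup, and
\[
u_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad U=\{u_t:t\in\R\},\qquad V=\{u_{it}:t\in\R\}.
\]
Then $|u_z|\le2\log(1+|z|)$.

The \emph{stabilizer} of an orbit $\Gamma gH\subset F$ is $\Gamma\cap gHg^{-1}$, defined up to conjugacy. There are countably many compact $H$-orbits, and they correspond, finitely many to one, to the closed totally geodesic surfaces in $M$. If $Z$ is a union of compact orbits, we say that $Z$ \emph{carries} $S$ if $S<gHg^{-1}$ for some $g$ with $\Gamma g\in Z$.

The subspace $\rr=i\,\mathfrak{sl}_2(\R)$ is an $\Ad(H)$-invariant complement to the Lie algebra of $H$. We give it the Hilbert--Schmidt norm, which is invariant under $\PSO(2)$, and use coordinates
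\[
w=i\begin{pmatrix}w^0&w^+\\w^-&-w^0\end{pmatrix}.
\]
Then $\Ad(u_{-t})$ sends $(w^+,w^0,w^-)$ to $(w^++2w^0t-w^-t^2,\ w^0-w^-t,\ w^-)$. The rotations of the functional $w^-$ span the dual of $\rr$. So there are $k_1,k_2,k_3\in\PSO(2)$ and $\theta_0\in(0,1)$ such that
\begin{equation}\label{rotate}
\max_l\big|(\Ad(k_l^{-1})w)^-\big|\ge\theta_0\|w\|\qquad\text{for all }w\in\rr.
\end{equation}
Let $E_r=\{w:\|w\|\le r,\ |w^-|\ge\theta_0r/2\}$. The three sets $\Ad(k_l)E_r$ cover the shell $\{r/2<\|w\|\le r\}$.

\begin{lem}\label{disjoint}
There exists $\theta_1\in(0,1)$ such that the following holds: Suppose $0<r\le\theta_1\eta$ and $T=(\eta/r)^{1/2}$. Then there is a set of at least $\theta_1T$ times $t\in[0,T]$ for which the compact sets $\Ad(u_{-t})E_r$ are pairwise disjoint and lie in $\{\theta_1\eta<\|w\|<\eta\}$.
\end{lem}

\begin{proof}
On $E_r$ we have $|w^0/w^-|\le2/\theta_0$, and $\Ad(u_{-t})$ subtracts $t$ from this ratio. So times that are $5/\theta_0$ apart give disjoint sets. When $t$ exceeds an absolute constant, the norm on $\Ad(u_{-t})E_r$ is between $\theta_0rt^2/4$ and $2rt^2$. We take times in $[T/4,T/2]$, and $\theta_1$ small.
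\end{proof}

\subsection{Preliminary definitions}

\subsubsection{Conformal measures}

Let $\omega$ be a smooth closed 1-form on $M$, with class $\varphi$ and supremum norm $s$. Let $h$ be a primitive of its lift to $\H^3$. We also regard $h$ as the function $g\mapsto h(go)$ on $G$. For $x=\Gamma g_0\in F$ and $g\in G$, we let
\[
c(x,g)=h(g_0g)-h(g_0).
\]
This is a continuous cocycle, with $|c(x,g)|\le s|g|$. In particular
\begin{equation}\label{poly}
(1+|z|)^{-2s}\le e^{c(x,u_z)}\le(1+|z|)^{2s}.
\end{equation}
The formula $\pi_gf(x)=e^{c(x,g)}f(xg)$ defines a representation of $G$ on functions on $F$.

\begin{defn}
A finite measure $\nu$ on $F$ is \emph{conformal} under $g$ if $\nu(\pi_gf)=\nu(f)$ for all $f\in C(F)$. It is conformal under a subgroup if it is conformal under each element.
\end{defn}

Equivalently, if $\tilde\nu$ is the $\Gamma$-invariant lift of $\nu$ to $G$, then $e^{-h}\tilde\nu$ is invariant under right multiplication by $g$. A measure that is conformal under $H$ is invariant under $\PSO(2)$.

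\subsubsection{Framing maps}

Suppose $S=\mathsf fS_0\mathsf f^{-1}$, where $S_0<H$ is a cocompact lattice and $\mathsf f$ is $K$-quasiconformal. When $S$ is Fuchsian we take $\mathsf f\in G$. For $g\in H$, let $\tilde\Phi(g)\in G$ be the element that agrees with $\mathsf f\circ g$ at $0$, $1$ and $\infty$. Then $\tilde\Phi$ is continuous and equivariant for $S_0\to S$. It descends to maps from $Y=S_0\bs H$ to $S\bs G$ and to $F$. We call the second one the \emph{framing map} $\Phi\from Y\to F$. We write $m$ for the $H$-invariant probability measure on $Y$.

\begin{lem}\label{framing}
As $K\to1$, the element $g^{-1}\tilde\Phi(y)^{-1}\tilde\Phi(yg)$ tends to the identity, uniformly in $S$, in $y\in H$, and in $g$ in a compact subset of $H$. It is equal to the identity when $S$ is Fuchsian.
\end{lem}

\begin{proof}
The map $\mathsf f_y=\tilde\Phi(y)^{-1}\circ\mathsf f\circ y$ is $K$-quasiconformal and fixes $0,1,\infty$. It therefore tends uniformly to the identity as $K\to1$. The element $\tilde\Phi(y)^{-1}\tilde\Phi(yg)$ agrees with $\mathsf f_y\circ g$ at these three points.
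\end{proof}

\subsubsection{Weighted sequences}

\begin{defn}
Suppose $s\le1/10$. A \emph{weighted sequence} for $\omega$ is a sequence of $K_i$-quasi-Fuchsian subgroups $S_i<\Gamma$ with $K_i\to1$, together with continuous functions $\psi_i\from Y_i\to\R$ such that
\[
\psi_i(yg)-\psi_i(y)-c(\Phi_i(y),g)\to0,
\]
uniformly in $y\in Y_i$ and in $g$ in compact subsets of $H$. Its \emph{measures} are $\nu_i=\Phi_{i*}(e^{\psi_i}m_i)$.
\end{defn}

Each $g\in H$ is a product of at most $|g|+1$ elements with $|\cdot|\le1$. So for all large $i$, and all $y$ and $g$,
\begin{equation}\label{lipschitz}
|\psi_i(yg)-\psi_i(y)|\le|g|/8+1.
\end{equation}

\begin{lem}\label{weights}
Suppose $S_i$ is $K_i$-quasi-Fuchsian with $K_i\to1$. Suppose $\varphi_i\to\varphi$ in $H^1(M;\R)$, with $\|\varphi\|\le1/10$, and that $\varphi_i(\gamma)\le\kappa_i\ell(\gamma)$ for all $\gamma\in S_i$, where $0<\kappa_i\to0$. Then, after finitely many terms are dropped, the $S_i$ form a weighted sequence for the harmonic form in the class $\varphi$.
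\end{lem}

\begin{proof}
For $\gamma\in S_i$, let $\gamma_0\in H$ be the corresponding element of the Fuchsian model. By Lemma \ref{framing}, for large $i$ the distance from $\tilde\Phi_i(y)o$ to $\tilde\Phi_i(yg)o$ is at most $2|g|+2$ for all $y,g\in H$. Hence $\ell(\gamma)\le2|\gamma_0|$, and the function
\[
b_i(y)=\sup_{\gamma\in S_i}\big(\varphi_i(\gamma)-2\kappa_id(yo,\gamma_0o)\big)
\]
on $H$ is finite. It satisfies $|b_i(yg)-b_i(y)|\le2\kappa_i|g|$ and $b_i(\gamma_0y)=b_i(y)+\varphi_i(\gamma)$. Let $h_i$ be a primitive of the harmonic form in the class $\varphi_i$. Then $\psi_i=h_i\circ\tilde\Phi_i-b_i$ descends to $Y_i$. It has the required property by Lemma \ref{framing}, since the harmonic forms converge uniformly.
\end{proof}

\subsection{Limits away from totally geodesic surfaces}

Let $Z$ be a finite union of compact $H$-orbits. Choose $\eta>0$ so that $(z,w)\mapsto z\exp(w)$ is a diffeomorphism from $Z\times\{w\in\rr:\|w\|<\eta\}$ onto an open tube around $Z$. For $r<\eta$, let $O_r$ be the part of the tube where $\|w\|\le r$. Let $F_Z$ be the complement in $F$ of the part where $\|w\|<\theta_1\eta$. This set is compact, and $F_Z=F$ if $Z$ is empty.

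The next proposition shows that mass cannot accumulate near $Z$, except at distances that tend to $0$ along the sequence.

\begin{prop}\label{limit}
Suppose $\nu_i$ are the measures of a weighted sequence.
\begin{enumerate}[(1)]
\item There exists $C=C(\eta)$ such that for each $r\le\theta_1\eta$ and all sufficiently large $i$,
\[
\nu_i(O_r\sm O_{r/2})\le Cr^{1/4}\nu_i(F_Z).
\]
If all the $S_i$ are Fuchsian, the threshold for $i$ does not depend on $r$.
\item If $Z$ carries none of the $S_i$, then $\nu_i(F_Z)>0$. A subsequence of $\nu_i/\nu_i(F_Z)$ converges, against functions in $C_c(F\sm Z)$, to a nonzero finite measure on $F\sm Z$ that is conformal under $H$.
\end{enumerate}
\end{prop}

\begin{proof}
For $l=1,2,3$, let $Y^l=\Phi_i^{-1}\big(Z\exp(\Ad(k_l)E_r)\big)$. These sets cover $\Phi_i^{-1}(O_r\sm O_{r/2})$. Let $t$ range over the times given by Lemma \ref{disjoint}. Right multiplication by $k_lu_t$ takes $Z\exp(\Ad(k_l)E_r)$ to $Z\exp(\Ad(u_{-t})E_r)$. The latter sets are compact and pairwise disjoint, and they lie in the interior of $F_Z$.

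By Lemma \ref{framing}, for large $i$ and fixed $l$ the sets $Y^lk_lu_t$ are therefore pairwise disjoint and lie in $\Phi_i^{-1}(F_Z)$. In the Fuchsian case this holds for every $i$. By \eqref{lipschitz}, each of them has $e^{\psi_i}m_i$-measure at least $e^{-1}(1+T)^{-1/4}$ times that of $Y^l$. Hence
\[
\nu_i(O_r\sm O_{r/2})\le\frac{3e(1+T)^{1/4}}{\theta_1T}\,\nu_i(F_Z),
\]
and (1) follows since $T=(\eta/r)^{1/2}$.

The preimage of the tube in $G$ is a disjoint union of open tubes around cosets of $H$. If $\Phi_i(Y_i)$ missed the interior of $F_Z$, the connected set $\tilde\Phi_i(H)$ would lie in one of them. Then $S_i$ would preserve that coset, and $Z$ would carry $S_i$. So $\nu_i(F_Z)>0$.

By (1), the normalized measures are bounded on compact subsets of $F\sm Z$, so a subsequence converges to some $\nu$. The bounds in (1) are summable over dyadic $r$, so $\nu$ is finite. Since $F_Z$ is compact, $\nu(F_Z)\ge1$. Finally, for $f\in C_c(F\sm Z)$ and $g\in H$, the invariance of $m_i$ gives
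\[
\nu_i(f)=\int f(\Phi_i(yg))\,e^{\psi_i(yg)-\psi_i(y)}\,e^{\psi_i(y)}\,dm_i(y).
\]
The product of the first two factors differs from $\pi_gf(\Phi_i(y))$ by $o(1)$. Both vanish unless $\Phi_i(y)$ lies in a fixed compact subset of $F\sm Z$. So $\nu(\pi_gf)=\nu(f)$.
\end{proof}

\section{Rigidity for conformal measures}\label{sec:rigidity}

In this section we prove the following theorem.

\begin{thm}\label{rigidity}
There exists $s_0=s_0(M)\in(0,1/300]$ such that the following holds: Suppose $\omega$ is a closed 1-form with supremum norm $s\le s_0$ and class $\varphi\ne0$. Then every finite measure on $F$ that is conformal under $H$ is concentrated on countably many compact $H$-orbits, and $\varphi$ vanishes on the stabilizer of each of them.
\end{thm}

\textbf{Throughout this section}, $s\le1/300$, and $\nu$ is a probability measure that is conformal under $H$. The restriction of $\nu$ to an $H$-invariant Borel set is again conformal. So we may treat separately the orbits of positive measure, in Section \ref{sec:atoms}, and the case in which every orbit is null, in Sections \ref{sec:scales} and \ref{sec:drift}.

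\subsection{Orbits of positive measure}\label{sec:atoms}

We write $\delta(\Delta)$ for the critical exponent of a discrete group $\Delta$.

\begin{thm}[\cite{Sol24}; \cite{MR03}, Section 9.5]\label{solan}
There exists $\epsilon_\Gamma>0$ such that for every $g\in G$, the group $\Delta=\Gamma\cap gHg^{-1}$ is either a lattice in $gHg^{-1}$ or has $\delta(\Delta)\le1-\epsilon_\Gamma$.
\end{thm}

For non-arithmetic $\Gamma$ this is Solan's theorem. For arithmetic $\Gamma$ it is classical, since $\Delta$ is then a lattice as soon as it is non-elementary.

\begin{lem}\label{atoms}
Suppose $s^2<2\epsilon_\Gamma$ and $\nu(\Gamma gH)>0$. Then the orbit $\Gamma gH$ is compact, and $\varphi$ vanishes on its stabilizer $\Delta$.
\end{lem}

\begin{proof}
The restriction of $e^{-h}\tilde\nu$ to $gH$ is a nonzero right-invariant Radon measure, so it is a Haar measure. Both it and $\tilde\nu$ are invariant under $\Delta$. Hence $h$ is $\Delta$-invariant, which means that $\varphi|_\Delta=0$.

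Since $\nu$ is finite, $e^h$ is integrable on the complete hyperbolic surface $\Delta\bs g\H^2$. The function $e^{h/2}$ has Rayleigh quotient at most $s^2/4$, so the bottom of the spectrum of this surface is at most $s^2/4$. By Sullivan's formula \cite{Sul87}, the bottom of the spectrum is $\delta(\Delta)(1-\delta(\Delta))$ if $\delta(\Delta)\ge1/2$, and $1/4$ otherwise. Therefore $1-\delta(\Delta)\le s^2/2<\epsilon_\Gamma$. By Theorem \ref{solan}, $\Delta$ is a lattice. It has no parabolic elements, so it is cocompact.
\end{proof}

\subsection{Counting good scales}\label{sec:scales}

In this subsection and the next we assume that every $H$-orbit is $\nu$-null. Our goal here is to find nearby pairs of points at scales where the weight along the horocycle is spread out.

\subsubsection{The transverse measures}

Fix a small $\eta>0$, so that $w\mapsto\exp(w)H$ is injective on $\{\|w\|<\eta\}$. The right $H$-invariant measure $e^{-h}\tilde\nu$ comes from a Radon measure $\sigma$ on $G/H$, which has no atoms. For $x=\Gamma g_0$ and $E\subset\{\|w\|<\eta\}$, we let
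\[
\sigma_x(E)=e^{h(g_0)}\,\sigma(g_0\exp(E)H).
\]
This does not depend on the choice of $g_0$, and it is bounded uniformly in $x$. If $g\in H$, and both $E$ and $\Ad(g)E$ lie in $\{\|w\|<\eta\}$, then
\begin{equation}\label{equivariance}
\sigma_{xg}(E)=e^{c(x,g)}\sigma_x(\Ad(g)E).
\end{equation}
We abbreviate $\sigma_x(\{\|w\|\le r\})$ to $\sigma_x(r)$.

\begin{lem}\label{frostman}
There exists $C_\nu$ such that $\int\sigma_x(r)\,d\nu(x)\le C_\nu r^{1/4}$ for all small $r$.
\end{lem}

\begin{proof}
Let $I(E)=\int\sigma_x(E)\,d\nu(x)$. This is a finite measure, and $I(\{0\})=0$. By conformality and \eqref{equivariance},
\[
I(E)=\int e^{2c(x,g)}\sigma_x(\Ad(g)E)\,d\nu(x)\le e^{2s|g|}\,I(\Ad(g)E).
\]
In particular $I$ is invariant under $\PSO(2)$. Summing over the times of Lemma \ref{disjoint}, we get
\[
I(\{r/2<\|w\|\le r\})\le3I(E_r)\le\frac{3(1+T)^{4s}}{\theta_1T}\,I(\{\|w\|<\eta\}),
\]
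where $T=(\eta/r)^{1/2}$. The right side is $O(r^{1/4})$, and we sum over dyadic shells.
\end{proof}

Below, $C$ denotes an absolute constant, and all radii are small compared with the injectivity radius of $F$. Let $H_r$ be the ball of radius $r$ about the identity in $H$. For $E\subset\{\|w\|\le r\}$ we have
\begin{equation}\label{box}
C^{-1}r^3\sigma_x(E)\le\nu(x\exp(E)H_r)\le Cr^3\sigma_x(E).
\end{equation}
When $E=\{\|w\|\le r\}$, the box $x\exp(E)H_r$ contains $B(x,r/C)$ and is contained in $B(x,Cr)$.

For a Borel set $D\subset F$ and $r\le R$, we also have
\begin{equation}\label{cover}
\int\frac{\nu(D\cap B(x,R))}{\nu(B(x,r))}\,d\nu(x)\le C(R/r)^6\,\nu(D).
\end{equation}
Indeed, by Fubini's theorem it suffices to bound the integral of $1/\nu(B(x,r))$ over a ball of radius $R$. That ball is covered by $C(R/r)^6$ balls of radius $r/2$, and each of these contributes at most $1$. The same reasoning shows that $1/\sigma_x(r)$ is $\nu$-integrable. From \eqref{box} and \eqref{cover} we obtain, for $L\ge1$,
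\begin{equation}\label{doubling1}
\int\frac{\sigma_x(r)}{\sigma_x(r/L^2)}\,d\nu(x)\le CL^6.
\end{equation}

\subsubsection{The weight along a horocycle}

Let $W_x(T)=\int_{-T}^Te^{c(x,u_t)}\,dt$.

\begin{lem}\label{doubling2}
For every $T>0$ and every positive integer $L$, we have $\int W_x(LT)/W_x(T)\,d\nu(x)\le2L$.
\end{lem}

\begin{proof}
Let $\lambda_x$ be the measure $e^{c(x,u_t)}dt$ on $\R$. The cocycle identity gives $W_{xu_t}(T)=e^{-c(x,u_t)}\lambda_x([t-T,t+T])$. By conformality, the integral in the statement equals
\[
\int\!\!\int_{-LT}^{LT}\frac{dt}{W_{xu_t}(T)}\,d\nu(x)=\int\!\!\int_{-LT}^{LT}\frac{d\lambda_x(t)}{\lambda_x([t-T,t+T])}\,d\nu(x).
\]
Each of the $2L$ consecutive intervals of length $T$ contributes at most $1$ to the inner integral.
\end{proof}

\subsubsection{Pairs at good scales}

\begin{prop}\label{pairs}
There exist absolute constants $\delta_0>0$ and $L>1$ such that the following holds: Suppose $\mathcal C\subset F$ is a Borel set with $\nu(\mathcal C)>1-\delta_0$, and $a>0$. Put $r_n=L^{-2n}$ and $T_n=aL^n$. Then for infinitely many $n$ there are $x_n\in\mathcal C$ and $g_n\in G$, with $x_ng_n\in\mathcal C$, such that
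\begin{enumerate}[(1)]
\item $g_n$ is represented by a matrix within $Cr_n$ of the identity, whose lower left entry has imaginary part at least $\theta_0r_n/(2L^2)$ in absolute value;
\item $W_{x_n}(T_n/L)\le e^{-1}W_{x_n}(T_n)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $X\ge0$ is a random variable with $\mathbb E\,e^X\le e^b$, where $b>0$, and let $p=\mathbb P(X\ge1)$. Jensen's inequality on the event $\{X\ge1\}$ gives $\mathbb EX\le1+p(b-\log p)$. Hence
\begin{equation}\label{jensen}
p\ge(\mathbb EX-2)/b.
\end{equation}
We apply this on $(F,\nu)$, for large $n$, to
\[
X_n(x)=\log\frac{\sigma_x(r_n)}{\sigma_x(r_{n+1})},\qquad X'_n(x)=\log\frac{W_x(T_n)}{W_x(T_{n-1})}.
\]

Lemma \ref{frostman} and Jensen's inequality give $\mathbb E(-\log\sigma_x(r_n))\ge\frac n2\log L-O(1)$. The sum of the $X_n$ telescopes, so the Ces\`aro averages of $\mathbb EX_n$ have lower limit at least $\frac12\log L$. By \eqref{doubling1} we may take $b=\log(CL^6)$.

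Similarly, \eqref{poly} gives $W_x(T)\ge2T(1+T)^{-2s}$. So the Ces\`aro averages of $\mathbb EX_n'$ have lower limit at least $(1-2s)\log L$. By Lemma \ref{doubling2} we may take $b=\log(2L)$.

We now fix a large integer $L$. By \eqref{jensen} and $s\le1/300$, the Ces\`aro averages of $\mathbb P(X_n\ge1)$ and $\mathbb P(X_n'\ge1)$ have lower limits at least $1/13$ and $99/100$, respectively. Since $\nu$ is invariant under $\PSO(2)$, for infinitely many $n$ the set
\[
D_n=\{x:X_n(x)\ge1,\ \text{and }X_n'(xk_l)\ge1\text{ for }l=1,2,3\}
\]
has measure greater than $1/25$.

Let $\mathcal C'=\{x:xk_l\in\mathcal C\text{ for }l=1,2,3\}$, so that $\nu(F\sm\mathcal C')<3\delta_0$. For $x\in D_n$, by \eqref{box} the set
\[
J_x=x\exp\big(\{r_n/L^2<\|w\|\le r_n\}\big)H_{r_n}\subset B(x,Cr_n)
\]
has measure at least $C^{-1}\nu(B(x,r_n/C))$. Apply \eqref{cover} with $D=F\sm\mathcal C'$. By Markov's inequality, the points $x\in D_n$ for which $J_x$ misses $\mathcal C'$ have measure at most $C\delta_0$. So if $\delta_0$ is a small absolute constant, there are $x\in D_n\cap\mathcal C'$ and $x\exp(w)g\in J_x\cap\mathcal C'$, with $r_n/L^2<\|w\|\le r_n$ and $g\in H_{r_n}$.

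Choose $l$ for this $w$ by \eqref{rotate}, and put $x_n=xk_l$ and $g_n=k_l^{-1}\exp(w)gk_l$. The matrix $k_l^{-1}gk_l$ is real. So the lower left entry of $g_n$ has imaginary part $(\Ad(k_l^{-1})w)^-+O(r_n^2)$, which gives (1) for large $n$. Item (2) is the inequality $X_n'(x_n)\ge1$.
\end{proof}

\subsection{Extra invariance}\label{sec:drift}

The operators $\pi_{u_t}$ are positive isometries of $L^1(\nu)$. By \eqref{poly}, the integral of $\pi_{u_t}1(x)$ diverges in both time directions, so the flow is conservative. We can therefore use the ratio ergodic theorem of Hopf and Hurewicz (see \cite[Chapter 3]{Kre85}). For almost every $x$ there is a probability measure $\nu_x$ such that
\begin{equation}\label{ratio}
\lim_{T\to\pm\infty}\frac{\int_0^T\pi_{u_t}f(x)\,dt}{\int_0^T\pi_{u_t}1(x)\,dt}=\nu_x(f)\qquad\text{for all }f\in C(F).
\end{equation}
Moreover $\nu_x(f)$ is the conditional expectation of $f$ with respect to the $U$-invariant sets.

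Let $\mathcal G$ be the set of all $x$ for which the two limits in \eqref{ratio} exist and agree for every $f$. For $x\in\mathcal G$, the measure $\nu_x$ is conformal under $U$. Indeed, replacing $f$ by $\pi_{u_{t_0}}f$ changes the numerator by $O(|T|^{2s})$, while the denominator is at least a multiple of $|T|^{1-2s}$. A change of variable shows that $\mathcal G$ is invariant under $AU$, and that
\begin{equation}\label{AU}
\nu_{xu}=\nu_x\quad(u\in U),\qquad\nu_{xg}(f)=\frac{\nu_x(\pi_gf)}{\nu_x(\pi_g1)}\quad(g\in A).
\end{equation}

\begin{prop}\label{extra}
The set $\mathcal B=\{x\in\mathcal G:\nu_x\text{ is conformal under }V\}$ has positive measure.
\end{prop}

\begin{proof}
Let $C$ be the constant in Proposition \ref{pairs}(1). For $a>0$, let $\mathcal B_a$ be the Borel set of $x\in\mathcal G$ for which $\nu_x$ is conformal under some $u_{it}$ with $0<|t|\le Ca^2$. The elements of $V$ under which a given measure is conformal form a closed subgroup. So $\mathcal B$ is the decreasing intersection of the $\mathcal B_a$, and it suffices to show that $\nu(\mathcal B_a)\ge\delta_0$ for every $a$.

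Suppose this fails for some $a$. By the theorems of Lusin and Egorov, there is a compact set $\mathcal C\subset\mathcal G\sm\mathcal B_a$ with $\nu(\mathcal C)>1-\delta_0$, on which $x\mapsto\nu_x$ is continuous and the convergence in \eqref{ratio} is uniform for each $f$. Take $x_n$, $g_n$ and $T_n$ from Proposition \ref{pairs}, and put $x_n'=x_ng_n$. We pass to subsequences freely. Both $x_n$ and $x_n'$ converge to some $x\in\mathcal C$.

\begin{enumerate}
\item \textbf{The two horocycles separate along $UV$.}

Write $g_n=(g_{jk})$. The ratio $g_{21}/r_n$ converges to some $\zeta$ with $|\zeta|\le C$ and $\im\zeta\ne0$. We have $x_n'u_t=x_nu_t\cdot u_{-t}g_nu_t$, and
\[
u_{-t}g_nu_t=\begin{pmatrix}g_{11}-g_{21}t&g_{12}+(g_{11}-g_{22})t-g_{21}t^2\\g_{21}&g_{22}+g_{21}t\end{pmatrix}.
\]
Since $r_nT_n^2=a^2$, at $t=\tau T_n$ this matrix converges to $v(\tau):=u_{-\zeta a^2\tau^2}$, uniformly for $\tau\in[-1,1]$. By the cocycle identity,
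\begin{equation}\label{compare}
\pi_{u_t}f(x_n')=e^{-c(x_n,g_n)}\,\pi_{u_t}\big(\pi_{u_{-t}g_nu_t}f\big)(x_n).
\end{equation}

\item \textbf{Along each horocycle, time and position become independent.}

Define measures on $[-1,1]$ by
\[
d\lambda_n=\frac{T_ne^{c(x_n,u_{\tau T_n})}}{W_{x_n}(T_n)}\,d\tau,\qquad d\lambda_n'=\frac{T_ne^{c(x_n',u_{\tau T_n})}}{W_{x_n}(T_n)}\,d\tau.
\]
The first is a probability measure. By \eqref{compare} with $f=1$, the ratio of the two densities is bounded above and below. Let $\lambda$ and $\lambda'$ be their limits. Proposition \ref{pairs}(2) gives $\lambda(\{|\tau|\ge1/L\})>0$.

For $f\in C(F)$, the uniform convergence on $\mathcal C$ shows that
\[
\int_0^{\tau'}\big(f(x_nu_{\tau T_n})-\nu_{x_n}(f)\big)\,d\lambda_n(\tau)\to0,
\]
uniformly in $\tau'\in[-1,1]$. We integrate by parts against a $C^1$ function of $\tau$, and use $\nu_{x_n}\to\nu_x$. It follows that the image of $\lambda_n$ under $\tau\mapsto(\tau,x_nu_{\tau T_n})$ converges to $\lambda\otimes\nu_x$. In the same way, the corresponding image of $\lambda_n'$ converges to $\lambda'\otimes\nu_x$.

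\item \textbf{The two limits agree.}

Multiply \eqref{compare} by a continuous function $\chi(\tau)$, integrate, and pass to the limit. We obtain
\[
\nu_x(f)\int\chi\,d\lambda'=\int\chi(\tau)\,\nu_x(\pi_{v(\tau)}f)\,d\lambda(\tau).
\]
Taking $f=1$ identifies $\lambda'$. Then, for $\lambda$-almost every $\tau$,
\[
\nu_x(\pi_{v(\tau)}f)=\nu_x(\pi_{v(\tau)}1)\,\nu_x(f)\qquad\text{for all }f\in C(F).
\]
Choose such a $\tau\ne0$, and let $q=\nu_x(\pi_{v(\tau)}1)$. For $j\in\Z$ we have $q^j=\nu_x(\pi_{v(\tau)^j}1)$, which grows at most polynomially in $|j|$ by \eqref{poly}. So $q=1$, and $\nu_x$ is conformal under $v(\tau)$. It is also conformal under $U$, hence under $u_{it}$ with $t=-a^2\tau^2\im\zeta$. Thus $x\in\mathcal B_a$, which is a contradiction.\qedhere
\end{enumerate}
\end{proof}

For horospherical flows on abelian covers, non-exact forms do give conformal measures, as in the work of Babillot and Ledrappier \cite{BL98}. It is conformality under $A$ as well that is impossible. The proof uses the correspondence between such measures and harmonic functions, which goes back to Garnett \cite{Gar83}.

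\begin{lem}\label{harmonic}
If a nonzero finite measure $\nu'$ on $F$ is conformal under $AUV$, then $\varphi=0$.
\end{lem}

\begin{proof}
The measure $e^{-h}\tilde\nu'$ is right invariant under $AUV$. In the decomposition $G=\PSU(2)\cdot AUV$, it is the product of a finite measure and a right Haar measure. The map $g\mapsto go$ identifies $AUV$ with the upper half-space $\{(z,y):y>0\}$, and right Haar measure with $y^2\,d\mathrm{vol}$. The function $y^2$ is harmonic. So $e^{-h}\tilde\nu'$ projects to $\mathsf u\,d\mathrm{vol}$ on $\H^3$, for a positive harmonic function $\mathsf u$.

The function $e^h\mathsf u$ is $\Gamma$-invariant, so $\nabla\log\mathsf u$ descends to $M$. Its divergence is $-|\nabla\log\mathsf u|^2$. Integrating over $M$, we find that $\mathsf u$ is constant. Therefore $h$ is $\Gamma$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Choose $s_0\le1/300$ with $s_0^2<2\epsilon_\Gamma$. Lemma \ref{atoms} deals with the countably many orbits of positive measure. If some mass remains outside them, we normalize it to a probability measure $\nu$ for which every orbit is null.

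The set $\mathcal B$ of Proposition \ref{extra} is invariant under $AU$, by \eqref{AU} and because $A$ normalizes $V$. So $\nu|_{\mathcal B}$ is conformal under $AU$. It equals $\int_{\mathcal B}\nu_x\,d\nu(x)$, so it is also conformal under $V$. Lemma \ref{harmonic} gives $\varphi=0$, contrary to our assumption.
\end{proof}

\section{Almost invariant vectors for proper quotients}\label{sec:nonamenable}

\textbf{Throughout this section}, $N$ is a nontrivial normal subgroup of $\Gamma$. We fix a finite generating set of $\Gamma$, and prove the following.

\begin{thm}\label{folner}
For every $\epsilon>0$ and almost all nearly Fuchsian subgroups $S$, the space $\ell^2(SN\bs\Gamma)$ contains a unit vector that each generator moves by less than $\epsilon$.
\end{thm}

\subsection{Ergodicity on the space of circles}

We identify $G/H$ with the space of oriented round circles, with its Lebesgue measure class. Suppose $\Lambda<G$ is convex cocompact. Its Burger--Roblin measure on $\Lambda\bs G$ lifts to a measure on $G$ in the following class: $g\infty$ is distributed by the Patterson--Sullivan measure of $\Lambda$, the point $g0$ by Lebesgue measure, and the remaining coordinate by Haar measure on the diagonal subgroup of $G$.

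\begin{thm}[\cite{MO15}]\label{MO}
If $\Lambda$ is torsion-free and convex cocompact with $\delta(\Lambda)>1$, then $U$ acts ergodically on $\Lambda\bs G$ for the Burger--Roblin measure.
\end{thm}

The next lemma is a consequence of this theorem and other known results.

\begin{lem}\label{ergodic}
The group $N$ acts ergodically on $G/H$.
\end{lem}

\begin{proof}
We are free to make $N$ smaller. The normal closure in $\Gamma$ of a suitable high power of an element is free \cite{Del96}, so we may assume that $N$ is free. A nontrivial normal subgroup of a cocompact lattice has more than half of its critical exponent \cite{Rob05,Jae15}, so $\delta(N)>1$. The exponent of $N$ is the supremum of those of its finitely generated subgroups \cite{Sul79}, so one of them, $\Lambda$, has $\delta(\Lambda)>1$. By tameness \cite{Ago04,CG06} and the covering theorem \cite{Can96}, a finitely generated subgroup of $\Gamma$ is convex cocompact or is virtually a fiber group. Since $\Lambda$ is free, it is convex cocompact.

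We claim that the lifted Burger--Roblin measure class projects to an absolutely continuous class on $G/H$. Fix $g0$, outside the limit set, and send it to infinity. The circle $gH$ becomes a line with a uniformly distributed direction, through a point chosen by the Patterson--Sullivan measure. That measure is Ahlfors regular of dimension $\delta(\Lambda)>1$. By Marstrand's theorem \cite[Theorem 9.7]{Mat95}, its projection in almost every direction is absolutely continuous. The claim follows by Fubini's theorem.

The projected class is thus Lebesgue measure on a set $\mathcal A$ of positive measure. By Theorem \ref{MO}, every $N$-invariant Borel subset of $G/H$ either contains $\mathcal A$ or misses it, up to a null set. So the algebra of $N$-invariant sets has an atom $\mathcal A'$.

The group $\Gamma$ permutes the atoms. Let $\Gamma_0$ be the stabilizer of $\mathcal A'$. Then $\mathcal A'$ defines an $H$-invariant subset of $\Gamma_0\bs G$ that injects into $F$, up to a null set, and so has finite positive measure. By the Howe--Moore theorem, its indicator function is $G$-invariant. Hence $\mathcal A'$ is conull.
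\end{proof}

\subsection{The density of a surface in the cover}

Suppose Theorem \ref{folner} fails for some $\epsilon$. Then there are counterexamples $S_i$ that are $K_i$-quasi-Fuchsian, with $K_i\to1$, such that each compact $H$-orbit carries only finitely many of them. These surfaces need not equidistribute, but a part of each one does.

\begin{lem}\label{part}
After passing to a subsequence, there are probability measures $m_i'$ on $Y_i$ such that $\Phi_{i*}m_i'$ converges to Haar measure on $F$, and $\|g_*m_i'-m_i'\|\to0$ in total variation for each $g\in H$.
\end{lem}

\begin{proof}
Enumerate the compact $H$-orbits, and let $Z_j$ be the union of the first $j$ of them, or of all of them if there are fewer. Apply Proposition \ref{limit}(2) to a tail of the sequence, with $Z=Z_j$, $\omega=0$ and $\psi_i=0$. After normalizing, we get an $H$-invariant probability measure $\nu^j$ with $\nu^j(Z_j)=0$. By Ratner's theorem \cite{Rat91}, it is a convex combination of Haar measure and of the invariant measures on compact orbits outside $Z_j$. Distinct compact orbits equidistribute in $F$, by the theorem of Mozes and Shah \cite{MS95}. So $\nu^j$ converges to Haar measure as $j\to\infty$.

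Choose $\chi_j\in C_c(F\sm Z_j)$ with $0\le\chi_j\le1$ and $\nu^j(\chi_j)>1-1/j$. Then $\int|\chi_j(xg)-\chi_j(x)|\,d\nu^j<2/j$ for all $g\in H$. Take $i=i(j)$ far along the subsequence that defines $\nu^j$, and let $m_i'$ be the normalization of $(\chi_j\circ\Phi_i)m_i$. Then $\Phi_{i*}m_i'$ is within $O(1/j)$ of $\nu^j$ in a fixed metric for weak convergence. By Lemma \ref{framing}, $\|g_*m_i'-m_i'\|=O(1/j)$ whenever $|g|\le j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{folner}]
Let $\Lambda_i=S_iN$. Let $\mu_i$ be the image of $m_i'$ in $\Lambda_i\bs G$, and let $\tilde\mu_i$ be its lift to $G$. Let $\beta$ be the probability measure on $G$ with density proportional to $e^{-3|g|}$. The convolution $\mu_i*\beta$ is a probability measure on $\Lambda_i\bs G$. Its density with respect to Haar measure is $\rho_i(go)$, where $\rho_i(p)$ is a constant multiple of $\int e^{-3d(p,go)}\,d\tilde\mu_i(g)$. This integral converges because $\tilde\mu_i$ is dominated by the lift of a finite measure on $F$. The function $\log\rho_i$ on $\H^3$ is $3$-Lipschitz and $\Lambda_i$-invariant.

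Let $\mathcal X$ be the compact space of $3$-Lipschitz functions on $\H^3$ that vanish at $o$. For $f$ a $3$-Lipschitz function, write $f^g(p)=f(gp)-f(go)$. The group $G$ acts on $F\times\mathcal X$ by $(x,f)g=(xg,f^g)$. Since $N$ is normal, the set
\[
\Omega=\{(\Gamma g,f):f^{g^{-1}}\text{ is $N$-invariant}\}
\]
is well defined. It is compact and $G$-invariant. The map $\Lambda_ig\mapsto(\Gamma g,(\log\rho_i)^g)$ from $\Lambda_i\bs G$ to $\Omega$ is $G$-equivariant. Let $\lambda_i$ be the image of $\mu_i$, and pass to a limit $\lambda$. By Lemmas \ref{framing} and \ref{part}, $\lambda$ is $H$-invariant and projects to Haar measure on $F$.

Disintegrate $\lambda$ over $F$. For almost every $g\in G$, let $\hat\lambda_g$ be the distribution of $f^{g^{-1}}$ in the fiber over $\Gamma g$. The map $g\mapsto\hat\lambda_g$ is right $H$-invariant because $\lambda$ is $H$-invariant. It is left $N$-invariant by the definition of $\Omega$. By Lemma \ref{ergodic} it is essentially constant, which means that $\lambda$ is $G$-invariant. In particular, $\lambda_i*\beta\to\lambda$.

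The measure $\lambda_i*\beta$ is the image of $\rho_i\,dg$. By the invariance of Haar measure, $\int e^{f(go)}\,d(\lambda_i*\beta)=1$ for each $g\in G$. So $\int e^{f(go)}\,d\lambda=1$. On the other hand, $g\mapsto\int f(go)\,d\lambda$ is a homomorphism from $G$ to $\R$, so it is zero. By the equality case of Jensen's inequality, $f=0$ almost everywhere for $\lambda$. Therefore, for every $R$,
\[
\int\sup_{B(o,R)}|f|\;d(\lambda_i*\beta)\to0.
\]

Cut $\Lambda_i\bs G$ into translates of a bounded fundamental domain for $\Gamma$. Since $\log\rho_i$ is $3$-Lipschitz, $\sum_{\gamma\in\Lambda_i\bs\Gamma}\rho_i(\gamma o)$ is bounded above and below. By the last display, for each generator $\alpha$ we have
\[
\sum_{\gamma\in\Lambda_i\bs\Gamma}|\rho_i(\gamma\alpha o)-\rho_i(\gamma o)|\to0.
\]
So the vectors $\gamma\mapsto\rho_i(\gamma o)^{1/2}$, once normalized, are moved by less than $\epsilon$ for large $i$. This contradicts the choice of the $S_i$.
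\end{proof}

\section{Homology and the main theorem}\label{sec:final}

\subsection{The exceptional surfaces}

We call a compact $H$-orbit \emph{exceptional} if some nonzero class in $H^1(M;\R)$ vanishes on its stabilizer. The constant $s_0$ is the one in Theorem \ref{rigidity}.

\begin{prop}\label{finite}
There are only finitely many exceptional orbits.
\end{prop}

\begin{proof}
Suppose $Z_i$ are distinct exceptional orbits, with stabilizers $S_i$, and with classes $\varphi_i$ of norm $s_0$ vanishing on $S_i$. We may assume that $\varphi_i\to\varphi$. By Lemma \ref{weights}, the $S_i$ form a weighted sequence, whose measures $\nu_i$ we may take to be supported on $Z_i$. By Proposition \ref{limit}(2) with $Z$ empty, a subsequence of the normalized $\nu_i$ converges to a probability measure $\nu$ that is conformal under $H$.

Now let $Z$ be any compact orbit. For large $i$ we have $\nu_i(Z)=0$. Since the $S_i$ are Fuchsian, we can sum the estimate of Proposition \ref{limit}(1) over all dyadic shells. This gives $\nu_i(O_r)\le Cr^{1/4}\nu_i(F)$ for all small $r$, with $C$ independent of $i$. Hence $\nu(Z)=0$. This contradicts Theorem \ref{rigidity}.
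\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ be the union of the exceptional orbits, which are finite in number by Proposition \ref{finite}. We show that for some $K>1$ and $\kappa>0$, the quantitative statement holds for every $K$-quasi-Fuchsian subgroup that is not carried by $Z$. It implies that $H^1(M;\R)\to H^1(S;\R)$ is injective, and hence the first statement.

If there are no such $K$ and $\kappa$, we can find $K_i$-quasi-Fuchsian subgroups $S_i$ not carried by $Z$, and classes $\varphi_i$ of norm $s_0$, with $\varphi_i(\gamma)\le\kappa_i\ell(\gamma)$ for all $\gamma\in S_i$. Here $K_i\to1$ and $\kappa_i\to0$. We may assume that $\varphi_i\to\varphi$. Lemma \ref{weights} and Proposition \ref{limit}(2) give a nonzero finite measure on $F\sm Z$ that is conformal under $H$, for the harmonic form in the class $\varphi$. By Theorem \ref{rigidity} this measure is concentrated on exceptional orbits. But these all lie in $Z$.
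\end{proof}

\begin{proof}[Proof of Theorem \ref{quotients}]
Let $Q'<Q$ have finite index, and let $\Gamma'$ be its preimage in $\Gamma$. If $S$ is $K$-quasi-Fuchsian then so is $S\cap\Gamma'$, and the two groups have the same limit set. We apply Theorem \ref{main} to $\Gamma'$. For almost all nearly Fuchsian $S<\Gamma$, the image of $S\cap\Gamma'$ then has finite index in the abelianization of $Q'$. This proves (2). It also proves (1) for virtually nilpotent $Q$, because a subgroup of a finitely generated nilpotent group has finite index when its image in the abelianization does.

Let $\bar S$ be the image of $S$ in $Q$, so that $SN\bs\Gamma=\bar S\bs Q$. If $Q$ has property (T), we apply Theorem \ref{folner} with $\epsilon$ a Kazhdan constant. Then $\ell^2(\bar S\bs Q)$ has a nonzero invariant vector, so $\bar S$ has finite index.

Finally, suppose $Q$ is non-amenable. There exists $\epsilon>0$ such that, in any representation weakly contained in $\ell^2(Q)$, every unit vector is moved at least $\epsilon$ by some generator. If $\bar S$ is amenable then $\ell^2(\bar S\bs Q)$ is such a representation. So Theorem \ref{folner} gives (3).
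\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
There is nothing to prove if $\pi_1(M')$ is trivial. Otherwise, a subgroup of $N=\pi_1(M')$ has trivial image in the deck group, and we apply parts (2) and (3) of Theorem \ref{quotients}.
\end{proof}

\end{document}
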